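# The classification of Finsler spheres of constant flag curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify complete simply connected Finsler manifolds of flag curvature 1 in every dimension. They correspond bijectively to equivalence classes of pairs consisting of a skew-symmetric matrix and a totally real sphere in the complex affine quadric, subject to an open condition. We obtain infinite-dimensional families in all dimensions, prove that the geodesic flow is always conjugate to that of a Katok metric, and determine the geodesically reversible and the homogeneous examples. The main algebraic step is a smoothness criterion for Fano cone singularities.

## 1. Introduction

Finsler metrics are smooth off the zero section, strongly convex, and not necessarily reversible. A *Finsler sphere* will mean a complete simply connected Finsler manifold of dimension $m\ge2$ with flag curvature $K=1$. Put $n=m-1$ and $N=m+1$.

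### Previous results

Closed Finsler manifolds of constant curvature $K\le0$ are Riemannian or locally Minkowskian (Akbar-Zadeh). For $K=1$ the classification has been open [BFIMZ, X]. The following was known.

* Reversible Finsler spheres are round [B2, KM]. The Randers ones are the Katok metrics [BRS]. The projectively flat ones form an $m$-parameter family [B1].
* Bryant [B1] showed that local solutions depend on $m(m-1)$ functions of $m$ variables, and constructed an infinite-dimensional global family on $S^2$. For $m\ge3$, the only global examples we know of are the projectively flat ones and their Zermelo deformations.
* On $S^2$, the geodesic flow is conjugate to a Katok flow [BFIMZ], and geodesically reversible metrics are projectively flat [B2]. In higher dimensions the flow was known to be integrable [BFIMZ].
* Lange and Mettler [LaM] related the metrics on $S^2$ with all geodesics closed to Weyl structures on orbifolds. They obtained examples from the holomorphic discs of LeBrun and Mason [LM].
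* Homogeneous Finsler spheres are Randers, except possibly on $Sp(k)/Sp(k-1)$ [X].

### New results

On $\mathbb C^N$ let $\tau(y)=\sum y_j^2$, and put
$$\mathcal Q=\{\tau=1\},\qquad \mathcal C=\{\tau=0\}\setminus\{0\}.$$
For $A\in\mathfrak{so}(N)$ of operator norm $\|A\|<1$, put
$$\rho_z=e^{z(A-i)}\qquad(z\in\mathbb C).$$
Then $\tau\circ\rho_z=e^{-2iz}\tau$. A *pair* $(A,S)$ consists of such an $A$ and a closed, simply connected, totally real $m$-dimensional submanifold $S\subset\mathcal Q$ invariant under $\rho_\pi=-e^{\pi A}$.

A *disc* of the pair is a smooth map $h:\overline{\mathbb D}\to\mathbb C^N$, holomorphic in the unit disc $\mathbb D$, such that
$$\tau(h(w))=w,\qquad \gamma_h(t):=\rho_t\,h(e^{2it})\in S\quad(t\in\mathbb R).$$
The pair is *admissible* if it has a smooth family of discs $h_u$, indexed by the tangent rays $u$ of $S$, with the following properties. We write $\gamma_u=\gamma_{h_u}$.

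1. The vector $\gamma_u'(0)$ is nonzero and lies in the ray $u$.
2. The family of curves $\gamma_u$ is invariant under time translation.
3. The map $u\mapsto h_u(0)$ is an immersed Levi-nondegenerate real hypersurface of $\mathcal C$.

**Theorem 1.**

**(a)** *An admissible pair determines a Finsler metric $F_{A,S}$ on $S$ with $K=1$. Its unit speed geodesics are exactly the curves $\gamma_h$, where $h$ runs over all discs of the pair.*

**(b)** *Every Finsler sphere is isometric to some $(S,F_{A,S})$. The pair can be chosen so that the isometry group acts as a subgroup of $O(N)$ commuting with $A$.*

**(c)** *The isometries $F_{A,S}\to F_{A',S'}$ are exactly the restrictions of the polynomial automorphisms $G$ of $\mathbb C^N$ with $\tau\circ G=\tau$, $G\rho_t=\rho'_tG$ and $G(S)=S'$. If $G$ exists, then $A$ and $A'$ are conjugate under $O(N)$. If $\|A\|<1/3$, then $G\in O(N,\mathbb C)$.*

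**(d)** *Admissibility is a $C^\infty$-open condition on pairs. For the real unit sphere $S^m$, every pair $(A,S^m)$ is admissible. It gives the Katok metric $F_A$, whose unit sphere at $x$ is the round one translated by $Ax$.*

As in [LM], the open condition is expressed through the discs. We do not give an explicit inequality on $S$ equivalent to it.

Write the eigenvalues of $A$ as $\pm ia_j$, with $0\le a_j<1$ and $1\le j\le\lfloor N/2\rfloor$, together with $0$ if $N$ is odd.

**Corollary 2 (existence).** *Fix $A$. Every sufficiently small $\rho_\pi$-invariant vector field $v$ on $S^m$ defines a Finsler sphere, through*
$$S_v=\{\sqrt{1+|v(x)|^2}\,x+iv(x):x\in S^m\}.$$
*These are pairwise non-isometric up to the action of a finite-dimensional group. If the $a_j$ are rational, they depend on $m$ functions of $m$ variables and include metrics with no nonzero Killing field.*

**Corollary 3 (dynamics).** *The geodesic flow of $F_{A,S}$ is conjugate to that of $F_A$ by a diffeomorphism preserving the Hilbert contact forms. The multiset $\{a_j\}$ is a complete conjugacy invariant. In particular:*

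* *A Finsler sphere has either exactly $2\lfloor(m+1)/2\rfloor$ or infinitely many oriented prime closed geodesics.*
* *Its Holmes–Thompson volume is $\operatorname{vol}(S^m)/\prod(1-a_j^2)$.*

The first item proves, for $K=1$, the lower bound conjectured by Anosov.

**Corollary 4 (rigidity).**

**(a)** *If every geodesic of a Finsler sphere, traversed backwards, is a reparametrized geodesic, then the metric is one of Bryant's projectively flat metrics.*

**(b)** *Every homogeneous Finsler sphere is a Katok metric.*

**(c)** *The fundamental group of a complete Finsler $m$-manifold with $K=1$ is that of a Riemannian spherical space form of dimension $m$.*

The proof of Theorem 1(b) builds a complex cone from the metric and shows that its vertex is smooth. We use the idea of adapted complex structures, due to Lempert–Szőke and Guillemin–Stenzel; see [DK] for analytic Finsler metrics and [BL] for compactifications in the Zoll case. For $A=0$, our discs project to the discs in $\mathbb{CP}^m$ studied in [LM, L].

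## 2. Preliminaries

Let $(M,F)$ be a Finsler sphere, $\mathrm{pr}:\Sigma\to M$ its unit tangent bundle, and $\varphi_t$ its geodesic flow, with generator $E$.

**The antipodal map** ([Sh], [BFIMZ, §2]). The manifold $M$ is homeomorphic to $S^m$ and its isometry group is compact. Geodesics minimize up to time $\pi$. There is a fixed-point-free central isometry $\psi$ with $d\psi=\varphi_\pi$ on $\Sigma$.

**The structure equations** ([B1, §§2–3]). On the bundle of adapted oriented frames over $\Sigma$ we have the Hilbert form $\omega_0$, forms $\zeta_j=\omega_j-i\theta_j$ for $1\le j\le n$, and *real* forms $\kappa_{jk}$, such that
$$d\omega_0=-\tfrac i2\sum\zeta_j\wedge\bar\zeta_j,\qquad d\zeta_j=-i\omega_0\wedge\zeta_j-\sum\kappa_{jk}\wedge\zeta_k,\qquad \varphi_t^*\zeta_j=e^{-it}\zeta_j.\tag{1}$$
Here $\omega_0,\dots,\omega_n$ are the components of $d\,\mathrm{pr}$ in a frame orthonormal for the fundamental tensor. A change of frame acts on $\zeta$ by $SO(n)$.

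Let $J$ be the complex structure on $\ker\omega_0$ for which the $\zeta_j$ are complex linear. The vertical bundle is $\mathcal V=\{\omega_0=0,\ \zeta\in i\mathbb R^n\}$, so
$$d\varphi_{-t}(\mathcal V)=e^{tJ}\mathcal V.\tag{2}$$
The cases $t=\pi/2$ and $t=\pi/4$ of (2) determine $J$.

## 3. A smoothness criterion for cones

This section is independent of the others and has its own notation.

Let $R=\bigoplus_{k\ge0}R_k$ be a finitely generated normal domain with $R_0=\mathbb C$. Let $Y=\operatorname{Spec}R$ have dimension $N\ge2$, vertex $o$, and effective $\mathbb C^*$-action $\lambda\cdot y$. Assume that $Y^*=Y\setminus\{o\}$ is smooth and has a nowhere zero holomorphic $N$-form $\Omega$ with $\lambda^*\Omega=\lambda^I\Omega$, where $I>0$. Then $Y^*/\mathbb C^*$ is a Fano orbifold.

**Theorem 5.** *Suppose that, for every rational $\beta>0$ and every $y\in Y^*$ fixed by $e^{2\pi i\beta}$,*
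$$\beta I\ \ge\ \nu_1+\dots+\nu_N,\tag{3}$$
*where $e^{2\pi i\nu_j}$, with $\nu_j\in(0,1]$, are the eigenvalues of $e^{2\pi i\beta}$ on $T_yY$. Then $Y$ is smooth.*

The proof works equally for a pluricanonical form. By the formula in [LZ, §2], condition (3) says that the minimal log discrepancy at $o$ is at least $N$. Li and Zhou proved that it is at most $N$ and conjectured that equality forces smoothness, so Theorem 5 proves that prediction.

We use one result from [LZ, §2], obtained there by Mori's method: *every Fano orbifold receives a nonconstant morphism from some weighted projective line $\mathbb P(1,\ell)$.* Step 4 below is inspired by the characterization of projective space in [CMS, K].

*Proof.* Choose homogeneous generators $x_i$ of $R$, of degrees $d_i$, and put $|y|=\max|x_i(y)|^{1/d_i}$. For a polynomial map $f:\mathbb C\to Y$ put
$$\deg f=\max_i\deg(x_i\circ f)/d_i.$$

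**Step 1: a curve of least degree.** Restrict the morphism from $\mathbb P(1,\ell)$ to the affine line. Every algebraic $\mathbb C^*$-bundle on the line is trivial, so we obtain a nonconstant polynomial map $\mathbb C\to Y^*$. Degrees form a discrete set. Choose such a map $f_1$ of least degree $\beta$. Its *leading term*
$$y_0=\lim_{t\to+\infty}t^{-\beta}\cdot f_1(t)\in Y^*$$
is fixed by $e^{2\pi i\beta}$. Let $\nu_j$ be the corresponding exponents.

**Step 2: limits through the vertex.** Let $f_p:\mathbb C\to Y^*$ have degree at most $\beta$ and converge coefficientwise to a nonconstant $f$ with $f(0)=o$. We claim that
$$a:=\min_i\operatorname{ord}_0(x_i\circ f)/d_i\ \ge\ \beta.\tag{4}$$
We rescale as in Brody's lemma. Put
$$D_p(t)=\max_{i,\ k\ge1}\left(\frac{|(x_i\circ f_p)^{(k)}(t)|}{|f_p(t)|^{d_i}}\right)^{1/k}.$$
Take a closed disc about $0$ on which $f$ takes the value $o$ only at $0$. The maximum $M_p$ of $D_p$ on this disc tends to infinity and is attained at points $t_p\to0$. The maps
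$$g_p(t)=|f_p(t_p)|^{-1}\cdot f_p(t_p+t/M_p)$$
have bounded coefficients. A subsequence converges to a nonconstant $g$ satisfying $|(x_i\circ g)^{(k)}|\le|g|^{d_i}$ everywhere, for all $i$ and $k$. These inequalities show that $g$ avoids $o$. Hence $\deg g\ge\beta$.

The subharmonic function $\log|g|$ has total Riesz mass $\deg g$, and $\log|f|$ has mass $a$ at $0$. By weak convergence of Riesz measures, $\deg g$ is at most the mass of $\log|f|$ on any closed disc about $0$. This proves (4).

**Step 3: the family of minimal curves.** Choose a local parametrization $\Phi$ of $Y$ at $y_0$ that diagonalizes $e^{2\pi i\beta}$. Extend $\mathbb C\times Y^*\to\mathbb C$ to a holomorphic submersion over $\mathbb P^1$, using at infinity the coordinates $(1/t,c_1,\dots,c_N)$ defined by
$$y=t^\beta\cdot\Phi(t^{-\nu_1}c_1,\dots,t^{-\nu_N}c_N).$$
This formula does not depend on the branch of $\log t$. Since $0<\nu_j\le1$, the holomorphic sections are exactly the polynomial maps $f:\mathbb C\to Y^*$ of degree $\beta$ with leading term $y_0$.

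The normal bundle $\mathcal N_f$ of a section extends $f^*TY$. On the frame $\partial/\partial c_j$, the form $\Omega$ has size $|t|^{\beta I-\sum\nu_j}$. Therefore
$$\deg\mathcal N_f=\beta I-\sum\nu_j\ge0.$$
By deformation theory, the space of sections has dimension at least $\chi(\mathcal N_f)=N+\deg\mathcal N_f$.

Consider the affine variety of all polynomial maps to $Y$ of degree $\beta$ with leading term $y_0$. Avoiding $o$ is a Zariski open condition in it. Choose an irreducible component $P$ through $f_1$ of dimension at least $N+\deg\mathcal N_{f_1}$.

Rescaling $t$ grades $\mathbb C[P]$ by rational numbers: the coefficient of $t^k$ in $x_i\circ f$ has degree $d_i-k/\beta$. All nonconstant coefficients have positive degree. By (4), the fibre over $o$ of the evaluation map
$$e:P\to Y,\qquad e(f)=f(0),$$
consists only of the vertex $t^\beta\cdot y_0$ of $P$. So $e$ is finite, by the graded Nakayama lemma. It follows that $\dim P=N$, that $e$ is surjective, and that $\deg\mathcal N_f=0$.

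For general $f\in P$, the $N$-dimensional space $T_fP\subset H^0(\mathcal N_f)$ spans the fibre at $0$. Since the degree is zero, it trivializes $\mathcal N_f$.

The translations $f\mapsto f(\cdot+s)$ act on $P$. Their generator $\xi$ is a locally nilpotent derivation of degree $-1/\beta$, and the elements $\xi^kx_i$ generate $\mathbb C[P]$. The form $\Omega$ is constant on a global frame of $\mathcal N_f$, so translations preserve $e^*\Omega$.

**Step 4: the conjugates of $\xi$ commute.** Let $K'$ be the Galois closure of $\mathbb C(P)/\mathbb C(Y)$, with group $G$. Let $p:Y'=\operatorname{Spec}R'\to Y$ be the normalization of $Y$ in $K'$. It is the normalization of a component of a fibre power of $P$ over $Y$. Thus $R'$ is positively graded, and $p^{-1}(o)$ is its vertex $o'$.

The embeddings $\mathbb C(P)\to K'$ give finite maps $p_i:Y'\to P$. Let $\xi_i$ be the derivation of $K'$ lifting $\xi$ through $p_i$. The group $G$ permutes the $\xi_i$. Each has degree $-1/\beta$ and maps $R$ into $R'$.

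Fix $i,j$ and a general $f\in P$. The curve
$$B=\{(s,b)\in\mathbb C\times Y':p_i(b)=f(\cdot+s)\}$$
is finite over $\mathbb C$. At $(s,b)\in B$, the derivation $g\mapsto(\xi_jg)(b)$ of $R$ is a vector $v(s,b)\in T_{f(s)}Y$. By homogeneity and finiteness of $p$,
$$|(\xi_jx_k)(b)|\le C|f(s)|^{d_k-1/\beta}=O(|s|^{\beta d_k-1}).$$
Hence $(s^{-\beta})_*v=O(1/|s|)$. The components of $v$ in the frame $\partial/\partial c_k$ are therefore $O(|s|^{\nu_k-1})$, and so are bounded.

The components of $v$ in the global frame $T_fP$ of $\mathcal N_f$ are thus bounded regular functions on $B$, so they are locally constant. This frame is the one transported by the flow of $\xi_i$. Therefore $[\xi_i,\xi_j]=0$.

**Step 5: a vector group acts on $Y'$.** Suppose $g\in R'$ is killed by a power of $\xi_i$. Apply the homomorphism $\exp(t\xi_i):K'\to K'[[t]]$ to a monic equation for $g$ over $R$. It shows that $\exp(t\xi_i)g\in K'[t]$ is integral over the normal ring $R'[t]$. Hence $\xi_ig\in R'$.

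By commutativity and induction, all iterated derivatives of the $x_k$ by the $\xi_i$ lie in $R'$. Only finitely many are nonzero. They generate a ring whose normalization is $R'$, and the $\xi_i$ are locally nilpotent on that ring. So the vector group $V=\operatorname{span}_{\mathbb C}(\xi_i)$ acts algebraically on $Y'$.

*If the flow of $v\in V$ fixes $o'$, then $v=0$.* Indeed, $v^kx_i$ has degree $d_i-k/\beta$. It vanishes if this degree is negative. If the degree is zero, it is a constant that vanishes at $o'$. So every other orbit of $v$ projects to a polynomial map into $Y^*$ of degree less than $\beta$. By minimality these maps are constant, and $v=0$.

**Step 6: conclusion.** By Step 3, $V$ preserves $p^*\Omega$. It therefore preserves each component $D$ of the ramification divisor of $p$. Such a $D$ contains $o'$ and is fixed pointwise by some $g\ne1$ in $G$.

For $v\in V$, the flow of $gvg^{-1}-v$ is trivial on $D$. By Step 5, $gvg^{-1}=v$. Then $g$ fixes all the $\xi_i^kx_j$, which generate $K'$. This contradiction shows that there is no ramification divisor.

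By purity of the branch locus, $p$ is étale over $Y^*$. Thus $Y'\setminus\{o'\}$ is smooth. Since $V$ moves $o'$, all of $Y'$ is smooth. Hence $Y'=\mathbb C^N$, with positive weights $w_j$ satisfying $\sum w_j=I$, and $G$ acts linearly and freely off the origin.

Suppose $g\ne1$ lies in $G$. Diagonalize it compatibly with the grading, with eigenvalues $e^{2\pi ib_j}$, where $0<b_j<1$. Put $\beta'=\min b_j/w_j$, attained at $j=1$, say. Then $e^{2\pi i\beta'}$ fixes the image in $Y$ of the first coordinate vector, with exponents $\nu_j=1+\beta'w_j-b_j\in(0,1]$. Their sum exceeds $\beta'I$, contrary to (3). So $G$ is trivial and $Y$ is smooth. ∎

## 4. Proof of Theorem 1(b)

Let $(M,F)$ be a Finsler sphere.

### 4.1. Two complex structures

On $Y_2=\Sigma\times\mathbb R\times\mathbb D$, with coordinates $(u,r,w)$, put
$$\tau=e^{2r}w,\qquad\eta_j=\zeta_j+w\bar\zeta_j.$$
Declare $\omega_0+i\,dr$, $d\tau$ and the $\eta_j$ to be of type $(1,0)$. Then
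$$dw+2iw\omega_0=e^{-2r}d\tau+2iw(\omega_0+i\,dr)$$
is also of type $(1,0)$. Since $\kappa$ is real, (1) gives
$$d\omega_0=-\tfrac i2\sum\eta_j\wedge\bar\zeta_j,\qquad d\eta_j=-i\omega_0\wedge\eta_j-\sum\kappa_{jk}\wedge\eta_k+(dw+2iw\omega_0)\wedge\bar\zeta_j.$$
So the structure is integrable. Since $\omega_0+i\,dr=2i\,\partial r$,
$$2i\,\partial\bar\partial r=-d\omega_0=\frac{i}{2(1-|w|^2)}\sum\eta_j\wedge\bar\eta_j\ \ge0.\tag{5}$$

Write the points of $TM\setminus M$ as $su$, with $s>0$ and $u\in\Sigma$. The same calculation, with $w=e^{-2s}$, shows that the forms
$$\omega_0+i\,ds,\qquad\zeta_j+e^{-2s}\bar\zeta_j$$
define a complex structure there. Formula (5) holds with $s$ in place of $r$.

**Lemma 6.** *This structure extends to make the topological space $TM$ a complex manifold $X$, in which $M$ is a smooth totally real submanifold. The map $\Sigma\times[0,\infty)\to X$, $(u,s)\mapsto su$, is smooth, and isometries act holomorphically. If $\Gamma$ is a holomorphic map from the upper half-plane to $X$, smooth up to the boundary, with boundary curve $\gamma$ in $M$, then*
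$$s(\Gamma(t+i\epsilon))=\epsilon F(\gamma'(t))+o(\epsilon).\tag{6}$$

*Proof.* Let $x$ be a chart of $M$, regarded also as a function on $\Sigma$. By Borel's lemma, choose a smooth $\mathbb C^m$-valued function $Z(u,s)$ with Taylor series $\sum_k(is)^kE^kx/k!$ at $s=0$. Then
$$Z=x+is\,dx(u)+O(s^2).$$
Near $s=0$, it is therefore a diffeomorphism onto an open set in the oriented real blow-up of $\mathbb C^m$ along $\mathbb R^m$. We use $Z$ as a chart of $X$.

Write $dx=\sum_{a=0}^nc_a\omega_a$. Regarding $t$ as a variable, (1) gives
$$d(x\circ\varphi_t)=(c_0\circ\varphi_t)(\omega_0+dt)+\sum_j(c_j\circ\varphi_t)(\cos t\,\omega_j-\sin t\,\theta_j).$$
Substitute $t=is$ in the Taylor series. We get
$$dZ=C_0(\omega_0+i\,ds)+\sum_jC_j(\zeta_j+e^{-2s}\bar\zeta_j)+O(s^\infty),$$
with $(C_a)$ invertible at $s=0$.

In the chart $Z$, our complex structure thus agrees with the standard one to infinite order along $\mathbb R^m$. It extends smoothly across $\mathbb R^m$ and is integrable by continuity, so the Newlander–Nirenberg theorem applies. Transition maps and isometries are continuous and holomorphic off $M$, hence holomorphic. Finally, $s=F(\operatorname{Re}Z,\operatorname{Im}Z)+O(s^2)$, which gives (6). ∎

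### 4.2. Gluing

Let $Y_1$ be the quotient of $\mathbb C\times X$ by the relation $[z+\pi,x]=[z,\psi x]$. Put $\tau[z,x]=e^{-2iz}$. Identify $Y_2\setminus\{w=0\}$ with the open set $\{x\notin M\}\subset Y_1$ by
$$(u,r,e^{2i(t+is)})\longmapsto[\,ir-t-is,\ s\varphi_tu\,].\tag{7}$$
This bijection preserves $\tau$. It pulls the $(1,0)$-forms $dz$, $\omega_0+i\,ds$ and $\zeta_j+e^{-2s}\bar\zeta_j$ back to
$$\frac{i\,d\tau}{2\tau},\qquad\omega_0+i\,dr-\frac{i\,d\tau}{2\tau},\qquad e^{-it}\eta_j.$$
So it is biholomorphic. We obtain a connected complex $N$-manifold $Y^*=Y_1\cup Y_2$ and a holomorphic submersion $\tau:Y^*\to\mathbb C$ with $\tau^{-1}(1)=X$. The space is Hausdorff because each fibre of $\tau$ lies in one of the two pieces.

The formulas
$$\rho_{z'}[z,x]=[z+z',x],\qquad\rho_{t+is}(u,r,w)=(\varphi_tu,\ r+s,\ e^{-2it}w)$$
define a holomorphic $\mathbb C$-action with $\rho_\pi=\psi$. The isometries and the $\rho_t$, for real $t$, therefore generate a compact group $\mathcal K$, in which the $\rho_t$ are central.

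The function $r$ extends continuously to $Y^*$ by $r[z,x]=\operatorname{Im}z+s(x)$. It is plurisubharmonic, because $s\ge0$ is plurisubharmonic off $M$ and vanishes on $M$. The level set $\{r=0\}$ is an image of $\Sigma\times\overline{\mathbb D}$, so it is compact.

**Lemma 7.**

*(i) There is a smooth $\mathcal K$-invariant function $H$ on $Y^*$ with $H\circ\rho_z=H+\operatorname{Im}z$, whose level sets are compact and strictly pseudoconvex.*

*(ii) There is a smooth nowhere zero $(N,0)$-form $\Omega_0$, invariant under Killing flows, with $\rho_t^*\Omega_0=e^{-iNt}\Omega_0$.*

*Proof.* (i) By (5), the function $\chi=\frac14\log(1+e^{4s})$ is strictly plurisubharmonic on $X\setminus M$. It satisfies $\chi\ge\chi(0)+s/2$.

Let $\delta$ be the squared distance to $M$ in an invariant Hermitian metric. It is strictly plurisubharmonic near $M$ and is $O(s^2)$. Choose a small $s_0$ such that $\delta\le s/4$ on $\{s\le s_0\}$. On that set, replace $\chi$ by a regularized maximum of $\chi$ and $\chi(0)+s_0/8+\delta$. This gives a smooth, invariant, strictly plurisubharmonic function $\tilde\chi$ on $X$.

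Put $H=\operatorname{Im}z+\tilde\chi(x)$ on $Y_1$. Near $w=0$ it equals $r+\frac14\log(1+|w|^2)$, so it extends smoothly to $Y^*$. Its Levi form is semipositive, with kernel the tangent line to the $\rho$-orbit; along $w=0$ this follows from (5). Its level sets are compact because $H-r$ is bounded.

(ii) On $X\setminus M$ put
$$\alpha=(\omega_0+i\,ds)\wedge\bigwedge_j(e^s\zeta_j+e^{-s}\bar\zeta_j).$$
Isometries multiply $\alpha$ by their orientation sign, and $\psi^*\alpha=(-1)^n\alpha$. So $\Omega_0=e^{-iNz}dz\wedge\alpha$ descends to the quotient. Under (7) it becomes
$$\tfrac i2e^{nr}\,d\tau\wedge(\omega_0+i\,dr)\wedge\eta_1\wedge\dots\wedge\eta_n,$$
which is smooth and nowhere zero on all of $Y_2$.

It remains to modify $\alpha$ near $M$. Extend an invariant volume form of $M$ to a smooth $(m,0)$-form $\alpha_1$ near $M$, with the same equivariance as $\alpha$. Then $\alpha=a\alpha_1$, where $a$ extends continuously to $\Sigma\times\{0\}$ and is positive there. Interpolate linearly between $a$ and $1$, using a cutoff function of $s$ supported close to $0$. ∎

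### 4.3. The manifold $Y^*$ is $\mathbb C^N\setminus\{0\}$

The real flow $\rho_t$ has no orbit with a period in $(0,\pi]$. Where $\tau\ne0$, periods are multiples of $\pi$, and $\psi$ has no fixed point. Where $\tau=0$, periods are lengths of closed geodesics.

The closure of this flow is a central torus in $\mathcal K$. Hence there are arbitrarily small Killing fields $W$ for which
$$\tilde\rho_t=\rho_t\circ\exp(tW)$$
is central and periodic. Let $T_0$ be its least period. By compactness of $\{H=0\}$, for small $W$ the flow $\tilde\rho$ still has no orbit with a period in $(0,\pi]$, and $H$ increases at a uniformly positive rate in imaginary time.

Thus $\tilde\rho$ complexifies to a proper $\mathbb C^*$-action with finite stabilizers, with $\tilde\rho_z$ corresponding to $\lambda=e^{-2\pi iz/T_0}$. The quotient $\mathcal Z$ is a compact complex orbifold. By Lemma 7(i), $Y^*$ is the complement of the zero section in a negative orbifold line bundle $L^{-1}$. By the Kodaira–Baily embedding theorem [Ba], $Y^*=Y\setminus\{o\}$ for the normal affine cone
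$$Y=\operatorname{Spec}\bigoplus_{k\ge0}H^0(\mathcal Z,L^k).$$

Put $I=NT_0/2\pi$. The restriction of $\Omega_0$ to $\{H=0\}$ shows that $I$ is an integer and that $K_{\mathcal Z}\otimes L^I$ is smoothly trivial. So $\mathcal Z$ is Fano, and $H^1(\mathcal Z,\mathcal O)=0$ by Kodaira–Baily vanishing. Therefore $K_{\mathcal Z}\otimes L^I$ is holomorphically trivial. This provides the form $\Omega$ required in Section 3.

We verify (3). The element $e^{2\pi i\beta}$ acts as $\tilde\rho_{-T}$, where $T=\beta T_0$. Put $b=T/2\pi$, so that $\beta I=Nb$. If $b\ge1$, then (3) is immediate.

Otherwise, the existence of a fixed point forces $1/2<b<1$. The fixed point has $\tau=0$, since $e^{2iT}\ne1$. There the map acts on the coframe $(\omega_0+i\,dr,\ d\tau,\ \zeta)$ by $1$, by $e^{2iT}$, and by $e^{iT}$ times an element of $SO(n)$. Write the eigenvalues of that element as $e^{2\pi i\vartheta_j}$, with $|\vartheta_j|\le1/2$ and $\sum\vartheta_j=0$. Each $b+\vartheta_j$ is positive, so it is at least its representative in $(0,1]$ modulo $1$. Therefore
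$$\sum\nu_j\le1+(2b-1)+\sum_{j=1}^n(b+\vartheta_j)=Nb.$$

By Theorem 5, $Y$ is smooth. Let $\mathfrak m$ be the maximal ideal of $o$. A graded $\mathcal K$-invariant complement of $\mathfrak m^2$ in $\mathfrak m$ identifies $Y$ with $\mathbb C^N$ so that $\mathcal K$ acts linearly. Then $\rho$ is linear too. Its weights are positive, because $\rho_{is}y\to0$ as $s\to-\infty$.

### 4.4. Normalizing $\tau$

Now $\tau$ is a weighted homogeneous polynomial with no critical point outside $0$. By Milnor's theorems [M, §§6, 7, 9], $\tau^{-1}(1)$ is homotopy equivalent to a wedge of $\mu$ spheres of dimension $m$, where $\mu$ is the Milnor number. Since $\tau^{-1}(1)=TM$, we have $\mu=1$. So $0$ is a nondegenerate critical point.

Write $\tau(y)=y^TB(y)y$, where $B(y)=\int_0^1(1-t)\operatorname{Hess}\tau(ty)\,dt$. The local biholomorphism
$$y\longmapsto\big(B(0)^{-1}B(y)\big)^{1/2}y$$
is $\mathcal K$-equivariant and makes $\tau$ quadratic. It and its inverse commute with $\rho$, whose weights are positive, so both are polynomial. We may therefore assume that $\tau=\sum y_j^2$.

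The isometries and the maps $e^{it}\rho_t$ lie in a compact subgroup of $O(N,\mathbb C)$. Conjugate it into $O(N)$. Then $\rho_t=e^{t(A-i)}$ with $A\in\mathfrak{so}(N)$, and positivity of the weights gives $\|A\|<1$.

Take $S=M\subset X=\mathcal Q$ and $h_u(w)=(u,0,w)\in Y_2$. By (7) and Lemma 6, these maps form a smooth family of discs, and $\gamma_u$ is the geodesic with initial vector $u$. By (5), their centres form a strictly pseudoconvex hypersurface of $\mathcal C$. So the pair is admissible, and its curves $\gamma_u$ are the unit speed geodesics of $F$. Together with (a), proved next, this gives (b). ∎

## 5. Proof of Theorem 1(a), (c) and (d)

We use two standard facts about Riemann–Hilbert problems [G, O].

* A holomorphic bundle over $\overline{\mathbb D}$ with a maximal totally real boundary subbundle has a holomorphic frame $p_j$ in which that subbundle is spanned by the vectors $e^{ik_jt}p_j(e^{2it})$. The integers $k_j$ are the *partial indices*.
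* If all partial indices along a solution are at least $-1$, the linearized problem is surjective. Nearby solutions then form a manifold of dimension $\sum(k_j+1)$, which depends smoothly on the boundary condition.

Let $(A,S)$ be admissible, and let $\mathrm{pr}:\Sigma\to S$ be the bundle of tangent rays. Time translation defines a flow $\varphi_t$ on $\Sigma$, with generator $E$, and
$$h_{\varphi_tu}(w)=\rho_th_u(e^{2it}w).\tag{8}$$

### 5.1. The partial indices

Fix $h=h_u$ and $\gamma=\gamma_u$. Consider the bundle $h^*\ker d\tau$, with boundary subbundle $\rho_{-t}T_{\gamma(t)}S$ at $e^{2it}$. Choose a frame $p_0,\dots,p_n$ as above.

*The indices sum to $n$.* The relative volume form $\varpi=dy_1\cdots dy_N/d\tau$ satisfies $\rho_t^*\varpi=e^{-int}\varpi$. Since $S$ is simply connected, the squared phase of $\varpi|_S$ is $e^{i\vartheta}$ for a real function $\vartheta$. The difference $\vartheta\circ\rho_\pi-\vartheta$ is constant, and it is zero because $\vartheta$ is bounded.

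On the frame $e^{ik_jt}\rho_tp_j$ of $T_{\gamma(t)}S$, the value of $\varpi$ is
$$e^{i(\sum k_j-n)t}\,\varpi(p_0,\dots,p_n).$$
The last factor has no zero in the disc. Letting $t$ run from $0$ to $\pi$ gives $\sum k_j=n$.

*The indices are $(0,1,\dots,1)$.* Differentiating $h_u$ along $\sigma\in T_u\Sigma$ gives a holomorphic section $\sigma(w)$ satisfying the boundary condition. The corresponding variation of $\gamma$ is
$$U_\sigma(t)=\rho_t\sigma(e^{2it}).$$
The values $U_\sigma(0)$ fill $T_{\gamma(0)}S$, so all $k_j\ge0$.

For vertical $\sigma$ we have $U_\sigma(0)=0$. By condition 1, the derivatives $U'_\sigma(0)$ then fill an $n$-dimensional complement of $\gamma'(0)$. A component of index zero is constant, so these derivatives lie in the span of those $p_j(1)$ with $k_j\ge1$. There must be at least $n$ such indices, which proves the claim.

It also follows that the section given by $E$ has a nonzero component of index zero. We may take it as $p_0$, so that $p_0=(A-i)h+2iwh'$ by (8).

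The map $\sigma\mapsto\sigma(\cdot)$ is injective by condition 1. Its target has dimension $2n+1$, so it is bijective. Thus
$$\sigma(w)=\omega(\sigma)\,p_0+\sum_{j=1}^n\big(c_j(\sigma)+w\,\overline{c_j(\sigma)}\big)p_j,\tag{9}$$
where $(\omega,c):T_u\Sigma\to\mathbb R\oplus\mathbb C^n$ is an isomorphism.

### 5.2. The metric

Put $w=0$ in (9). It shows that $\ker\omega$, with the complex structure $J$ for which the $c_j$ are complex linear, is the CR structure of the hypersurface of centres. By (8), this structure is invariant under $\varphi_t$. Since $\omega(E)=1$, the form $\omega$ is smooth and invariant too.

By (9), $U_\sigma(t)=0$ exactly when $\omega(\sigma)=0$ and $c(\sigma)\in ie^{it}\mathbb R^n$. Hence the vertical bundle $\mathcal V$ lies in $\ker\omega$, and (2) holds.

Define the positively homogeneous function $F$ by $F(\gamma_u'(0))=1$. For a vertical vector field $V$, the derivative of $\gamma_u'(0)$ along $V$ is $d\,\mathrm{pr}[V,E]$, and $\omega([V,E])=0$. So $\omega$ is the Hilbert form of $F$.

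Differentiating (2) gives $[E,V]\equiv JV \pmod{\mathcal V}$. Consequently the fibre Hessian of $F$ satisfies
$$\operatorname{Hess}F(d\,\mathrm{pr}\,JV,\ d\,\mathrm{pr}\,JV)=d\omega(V,[V,E])=-d\omega(V,JV).\tag{10}$$
The right side is the Levi form. It is nondegenerate on $\mathcal V$, by condition 3 and the orthogonality of $\mathcal V$ and $J\mathcal V$. Each indicatrix is therefore a closed connected hypersurface with nondegenerate second fundamental form, so it is strongly convex.

Thus $F$ is a Finsler metric. Since $E$ is the Reeb field of $\omega$, the $\gamma_u$ are its unit speed geodesics.

Let $V\in\mathcal V_u$ have Levi length $1$. The vector $V_t=d\varphi_t(e^{tJ}V)$ is vertical and has Levi length $1$. The normal Jacobi field determined by $V$ is
$$U_V(t)=d\,\mathrm{pr}(e^{-tJ}V_t)=-\sin t\ d\,\mathrm{pr}(JV_t).$$
By (10), its squared length in the fundamental tensor along $\gamma$ is $\sin^2t$. Comparison with the expansion $t^2-Kt^4/3+O(t^5)$ gives $K=1$ for every flag.

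### 5.3. The two constructions are inverse

Construct $Y^*$ from $(S,F)$ as in Section 4. Define $\Psi:Y^*\to\mathbb C^N\setminus\{0\}$ by
$$\Psi(u,r,w)=\rho_{ir}h_u(w),\qquad\Psi[z,su]=\rho_{z+is}h_u(e^{-2s})\quad(s\ge0).$$
By (7) and (8), this map is well defined, continuous and $\rho$-equivariant. It preserves $\tau$. On $Y_2$, formula (9) gives
$$\rho_{-ir}\,d\Psi=(\omega+i\,dr)(A-i)h+(dw+2iw\omega)h'+\sum_j(c_j+w\bar c_j)p_j.$$

Since (2) determines $J$, both $c$ and $\zeta$ are $J$-linear coordinates that are imaginary on $\mathcal V$. They therefore differ by a real matrix. The vectors $(A-i)h,h',p_1,\dots,p_n$ form a basis of $\mathbb C^N$, because $d\tau(h')=1$. So $\Psi$ is locally biholomorphic on $Y_2$.

By continuity, $\Psi$ is holomorphic everywhere. Its restriction $X\to\mathcal Q$ is the identity on the maximal totally real submanifold $S$, so it is locally biholomorphic there too.

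The actions $\rho_{i\mathbb R}$ on source and target are free and proper, with compact quotients. Hence $\Psi$ is a covering of the simply connected space $\mathbb C^N\setminus\{0\}$, and so it is a biholomorphism. We use it to identify the two spaces.

Now let $h$ be *any* disc of the pair. The function $r\circ h$ is subharmonic and vanishes on the boundary, so it is at most $0$. For the map $\Gamma(z)=\rho_zh(e^{2iz})$ into $X$, this says that $s(\Gamma(z))\le\operatorname{Im}z$. By (6), $F(\gamma_h')\le1$.

On the other hand, $\gamma_h(t+\pi)=\psi(\gamma_h(t))$ is at distance $\pi$ from $\gamma_h(t)$. So $\gamma_h$ is a unit speed geodesic, and $h$ belongs to the family. This proves (a).

An isometry induces a biholomorphism between the spaces $Y^*$ that respects $\tau$ and $\rho$. It extends over $0$ by Hartogs' theorem, and it is polynomial because the weights are positive. Conversely, a map $G$ as in (c) takes discs to discs, so it is an isometry by (a).

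The derivative $dG_0$ shows that $A$ and $A'$ have the same eigenvalues. If $\|A\|<1/3$, all weights lie in $(2/3,4/3)$. No weight is then a sum of two or more weights, so $G$ is linear. This proves (c).

### 5.4. Openness

Discs are the holomorphic sections of $\tau:\mathbb C^N\setminus\{0\}\to\mathbb C$ over $\overline{\mathbb D}$ with totally real boundary condition $\rho_{-t}S$ over $e^{2it}$. This condition is well defined because $\rho_\pi S=S$.

For an admissible pair the partial indices are $(0,1,\dots,1)$. The discs thus form a compact, connected, transversally cut out solution manifold of dimension $2n+1$. By the implicit function theorem, every nearby pair has a $C^2$-close compact component in its space of discs. Time translation preserves components, which gives condition 2. Conditions 1 and 3 persist under $C^2$-small perturbation, after reindexing the discs by their initial rays.

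For $S=S^m$ and an orthonormal pair $p,q\in\mathbb R^N$, take
$$h(w)=\tfrac12\big(p+iq+w(p-iq)\big),\qquad\gamma_h(t)=e^{tA}(p\cos t+q\sin t).$$
The initial velocity is $q+Ap$, and $|Ap|<1$. So conditions 1 and 2 hold. The centres form the strictly pseudoconvex hypersurface $\{|y|^2=\frac12\}\subset\mathcal C$. The pair is admissible and its metric is $F_A$. This proves (d). ∎

## 6. Proofs of the corollaries

**Corollary 2.** Existence follows from Theorem 1(d). The maps $G$ of Theorem 1(c) have bounded degree, so they lie in a finite-dimensional group.

If the $a_j$ are rational, then $\rho_\pi$ has finite order, so $v$ can be prescribed freely on a small open set. Choose $v$ whose support is the union of the disjoint translates of a small spherical $m$-simplex.

By Theorem 1(c), a Killing field of the resulting metric extends to a polynomial vector field. This field is tangent to an open subset of $S^m$, hence to all of $S^m$. It is therefore a Killing field of $F_A$. The indicatrices of $F_A$ determine the round metric, so it is an infinitesimal rotation. It preserves $v$, so it vanishes at the vertices of the simplex, and is zero. ∎

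**Corollary 3.** By §5.3, the map $u\mapsto h_u(0)$ identifies $\Sigma$ with $\mathcal C/\rho_{i\mathbb R}$ and identifies $\varphi_t$ with $\rho_t$. This flow depends only on $A$.

The Hilbert forms $\omega^0$ of $F_A$ and $\omega^1$ of $F_{A,S}$ have the same Reeb field on this quotient. By (5), both $-d\omega^0$ and $-d\omega^1$ are positive for the transverse complex structure induced from $\mathcal C$. So every $\omega^\epsilon=(1-\epsilon)\omega^0+\epsilon\omega^1$, for $0\le\epsilon\le1$, is a contact form with that Reeb field. Solve
$$\iota_{V_\epsilon}d\omega^\epsilon=\omega^0-\omega^1,\qquad V_\epsilon\in\ker\omega^\epsilon.$$
The time-one map of $V_\epsilon$ pulls $\omega^1$ back to $\omega^0$.

Conversely, put $d(T)=\dim_{\mathbb C}\ker(\rho_T-1)$. The fixed set of $\varphi_T$ has dimension $2d(T)-1$ if $T\notin\pi\mathbb Z$, and $2d(T)-3$ if $T\in\pi\mathbb Z$. Negative values mean that it is empty. For $T=k\pi$, the number $d(T)$ is even when $k$ is odd, and has the parity of $N$ when $k$ is even. So the flow determines $d(T)$ for all $T$. Since $d(T)$ counts the weights lying in $(2\pi/T)\mathbb Z$, it determines the weights, starting from the largest.

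Choose a maximal torus of $SO(N)$ containing $e^{\mathbb RA}$. Its $2\lfloor N/2\rfloor$ null weight lines give prime closed geodesics of lengths $2\pi/(1\pm a_j)$. If there are only finitely many prime closed geodesics, each corresponding complex $\rho$-orbit is invariant under scalars and under the torus. It is then one of these lines.

Finally, the Holmes–Thompson volume is a fixed multiple of the contact volume. It therefore equals that of $F_A$, which is
$$\int_{S^m}(1-|Ax|^2)^{-N/2}\,dx=\frac{\operatorname{vol}(S^m)}{\sqrt{\det(1+A^2)}}=\frac{\operatorname{vol}(S^m)}{\prod(1-a_j^2)}.\qquad∎$$

**Corollary 4(a).** Let $\bar u$ be the ray opposite to $u$. By hypothesis, $\gamma_u(t)=\gamma_{\bar u}(-\chi(t))$ for an increasing diffeomorphism $\chi$ of $\mathbb R$ fixing $0$.

The reversal map preserves fibres and unparametrized orbits. By (2), its differential modulo $E$ takes $e^{tJ}\mathcal V_u$ to $e^{-\chi(t)J}\mathcal V_{\bar u}$. Two subspaces of such a family coincide exactly when their parameters differ by a multiple of $\pi$. Hence $\chi(t+\pi)=\chi(t)+\pi$, and so $\psi=\psi^{-1}$. Thus $e^{2\pi A}=1$, which forces $A=0$.

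Linear maps also preserve the cross-ratio of four such subspaces, which is the cross-ratio of the four numbers $e^{2it}$. So $e^{2it}\mapsto e^{-2i\chi(t)}$ extends to a Möbius map $\mu$, which exchanges the two sides of the unit circle.

The maps $[h_u]$ and $[h_{\bar u}\circ\mu]$ agree on the circle and glue to a rational curve in $\mathbb{CP}^m$. This curve meets the quadric $\{\tau=0\}$ with total multiplicity $2$, so it is a line. Every geodesic of the totally real submanifold $P=S/\{\pm1\}\subset\mathbb{CP}^m$ therefore lies in a complex line.

It follows that projection from any $x\in P$ maps $P\setminus\{x\}$ into the real projective space $\mathbb P(T_xP)$. Since $P$ is Zariski dense, we can choose coordinates in which it contains the coordinate points and $[1:\dots:1]$. At each coordinate point, that real projective space contains the standard projective frame, so it is the standard one.

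As $m\ge2$, all ratios $y_j/y_k$ are then real on a dense subset of $P$. So $P=\mathbb{RP}^m$ and the geodesics are its real lines. These are the metrics classified in [B1, §4]. ∎

**Corollary 4(b).** By Theorem 1(b), a compact connected group $G\subset SO(N)$ acts transitively on $S$. Since $S$ is a deformation retract of $\mathcal Q=TM$, the equivariant map
$$S\to S^m,\qquad y\mapsto\operatorname{Re}y/|\operatorname{Re}y|,$$
is a homotopy equivalence. It is thus surjective. By homogeneity it is a covering, hence a diffeomorphism. So $S=S_v$ for a $G$-invariant vector field $v$.

By Montgomery–Samelson and Borel, the connected groups acting transitively on spheres are
$$SO(N),\ U(k),\ SU(k),\ Sp(k),\ Sp(k)U(1),\ Sp(k)Sp(1),\ G_2,\ Spin(7),\ Spin(9).$$
In each case the fixed space of the stabilizer of $x$ is $\mathbb Fx$, where $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H\}$ is the commutant of $G$. Hence $v(x)=Bx$, with $B$ skew and $B^2=-b^2$ for some real $b$. So $S=gS^m$, where $g=\sqrt{1+b^2}+iB\in O(N,\mathbb C)$.

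Put $A'=g^{-1}Ag$. The matrix $e^{\pi A'}$ preserves $S^m$, so it is real. The eigenvalues of $\pi A'$ lie in $i(-\pi,\pi)$, so $\pi A'$ is its principal logarithm and is real too. By Theorem 1(c), $F$ is isometric to $F_{A'}$. ∎

**Corollary 4(c).** By Theorem 1(b), the deck group of the universal cover $M$ embeds in $O(N)$. It acts freely on $M$, hence on $TM=\mathcal Q$, hence on $S^m\subset\mathcal Q$. ∎
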